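# Schramm–Loewner curves and the Brownian frontier are Salem sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\kappa\in(0,8)$ we prove that the natural measure of chordal $\mathrm{SLE}_\kappa$ has Fourier dimension $1+\kappa/8$, the largest value its support allows. Hence the curve is almost surely a Salem set, and so are all of its smooth images, simultaneously. We deduce that the frontier of planar Brownian motion is a Salem set of dimension $4/3$. The proof carries the cell-by-cell cancellation argument of Chen, Li and Suomala for multiplicative cascades over to a model without spatial independence.

## 1. Introduction

The Fourier dimension of a finite measure $\nu$ on $\mathbb R^2$ is
$$\dim_F\nu=\sup\{s\le 2:\ |\widehat\nu(\xi)|=O(|\xi|^{-s/2})\}.$$
For a set $E$, $\dim_FE$ is the supremum of $\dim_F\nu$ over probability measures with compact support in $E$. One always has $\dim_FE\le\dim_HE$, and $E$ is a *Salem set* if equality holds [Ma]. The problem of finding the Fourier dimension of naturally occurring random sets and measures goes back to Mandelbrot and Kahane; see [Ka2].

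**Previous results.** The problem has been solved for:

- Brownian images, by Kahane [Ka1], and the Brownian graph, by Fraser and Sahlsten [FS];
- fractal percolation, by Shmerkin and Suomala [SS];
- Mandelbrot cascades, by Chen, Li and Suomala [CLS] and by Chen, Han, Qiu and Wang [CHQW], and cascades on curves, by Ryou and Suomala [RyS];
- Gaussian multiplicative chaos, by Lin, Qiu and Tan [LQT], following Garban and Vargas [GV].

These results use independent increments or a multiplicative structure in space.

The $\mathrm{SLE}_\kappa$ curves, which describe scaling limits of critical planar interfaces, have neither. Their Hausdorff dimension is
$$d=1+\kappa/8\qquad(0<\kappa<8)$$
by Rohde–Schramm [RoS] and Beffara [Be]. Lawler and Rezaei [LR] constructed their $d$-dimensional Minkowski content $\mu$, the *natural measure*. Rezaei and Zhan [RZ1, RZ2] obtained sharp bounds for all its correlation functions. These bounds give finite $s$-energy for $s<d$, which is Fourier decay in an averaged sense. Averaged decay does not imply pointwise decay. I know of no earlier positive lower bound for the Fourier dimension of $\mathrm{SLE}_\kappa$ for any $\kappa\in(0,8)$. The same applies to the Brownian frontier, whose Hausdorff dimension is $4/3$ by Lawler, Schramm and Werner [LSW1].

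**New results.** Fix $\kappa\in(0,8)$. Let $\gamma$ be chordal $\mathrm{SLE}_\kappa$ from $0$ to $\infty$ in the upper half-plane $\mathbb H$, with natural measure $\mu$.

**Theorem 1.** *Almost surely the following holds. For every open $V\subset\mathbb C$, every $C^\infty$ local diffeomorphism $\Phi:V\to\mathbb R^2$, every $\varphi\in C_c^\infty(V)$ and every $s<d$,*
$$\int e^{-2\pi i\,\xi\cdot\Phi(z)}\varphi(z)\,d\mu(z)=O(|\xi|^{-s/2})\qquad(|\xi|\to\infty).$$

The set $V$ may meet the real line, and $\Phi$ and $\varphi$ may depend on $\gamma$.

**Theorem 2.** (i) *Almost surely, $\gamma$ is a Salem set of dimension $d$. So is $\Phi(\gamma\cap V)$, for all $V,\Phi$ as above with $\gamma\cap V\neq\emptyset$.*

(ii) *Let $D$ be a bounded Jordan domain with $C^\infty$ boundary, and let $F:\mathbb H\to D$ be conformal. The natural measure $\mu_D=F_*(|F'|^d\mu)$ of the whole $\mathrm{SLE}_\kappa$ curve in $D$ satisfies $\dim_F\mu_D=1+\kappa/8$ almost surely.*

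Since $d>1$, Plancherel's theorem then shows that almost surely *every* orthogonal projection of $\mu_D$ onto a line has an $L^2$ density.

The *frontier* of a compact planar set is the boundary of the unbounded component of its complement.

**Theorem 3.** *The frontier of planar Brownian motion run for unit time is almost surely a Salem set of dimension $4/3$.*

**Method.** The idea of [CLS], which develops [SS], is to cut the Fourier integral into cells and condition on coarse information. The conditional mean is regular, so oscillation makes it small. The remaining terms are centred and conditionally independent, so their sum has size $(\sum_Q\mu(Q)^2)^{1/2}$, with tails good enough for a union bound over frequencies.

For SLE and cells of side about $1/|\xi|$, this predicts the size $|\xi|^{-d/2}$. The cells are not conditionally independent, but a weaker property suffices. We show that the oscillatory integral over one cell is centred against every product of integrals over distant cells, up to an error smaller than any power of $|\xi|$. This has two ingredients.

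1. The multi-point Green's function is smooth in one isolated variable, *uniformly* as the other points collide or approach the boundary (Section 3).
2. With overwhelming probability, there is a stopping time at which a given cell is conformally isolated from all distant points (Section 4).

Rezaei and Zhan [RZ2] noted that qualitative smoothness of Green's functions should follow from Hörmander's theorem. That theorem was used earlier for SLE observables, for example by Dubédat [Du]. The new point in the first ingredient is the uniformity.

## 2. Known facts

Constants may always depend on $\kappa$. We write $B(z,r)$ for an open disc, $dz$ for area measure, and $\mu(f)=\int f\,d\mu$. Put $a=2/\kappa$ and $\beta=4a-1>0$.

Let $W$ be a standard Brownian motion with filtration $(\mathcal F_t)$. Let $H_t$ be the unbounded component of $\mathbb H\setminus\gamma[0,t]$. The centred Loewner maps $Z_t:H_t\to\mathbb H$ solve
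$$dZ_t(z)=\frac{a}{Z_t(z)}\,dt+dW_t,\qquad Z_0(z)=z.$$

**(F1) The curve** [RoS, Be]. The curve $\gamma$ is continuous, tends to $\infty$, has Hausdorff dimension $d$, and is simple if $\kappa\le4$. Each $Z_t^{-1}$ extends continuously to $\overline{\mathbb H}$. The law of the trace is invariant under $z\mapsto-1/z$ [Zh1, MS].

**(F2) The natural measure** [LR, Theorem 1.1; Zh2, §2.3]. Almost surely, the measures $r^{d-2}\mathbf 1\{\operatorname{dist}(z,\gamma)\le r\}\,dz$ converge vaguely to $\mu$ as $r\to0$. The measure $\mu$ is the occupation measure of the natural parametrization. Its support is $\gamma$, and $\mu(\mathbb R)=0$. It is conformally covariant with exponent $d$.

It has the domain Markov property. If $T$ is a stopping time, then on $\{T<\infty\}$ the restriction of $\mu$ to $\mathbb H\setminus H_T$ is $\mathcal F_T$-measurable, and
$$\mu|_{H_T}=(Z_T^{-1})_*\big(|(Z_T^{-1})'|^d\,\tilde\mu\big),$$
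where $\tilde\mu$ is a copy of $\mu$ independent of $\mathcal F_T$. (By [LR], after each rational time $q$ the curve spends zero natural time outside $H_q$. Letting $q\downarrow T$ gives the same for $T$.)

**(F3) Green's functions** [RZ1, Theorem 1.1; RZ2, Theorem 1.1]. Let $\Omega_n$ be the set of $n$-tuples of distinct points of $\mathbb H$. Put $l_k=\operatorname{dist}(z_k,\{0,z_1,\dots,z_{k-1}\})$. The quantity
$$r^{n(d-2)}\,\mathbb P\big(\operatorname{dist}(z_k,\gamma)\le r\text{ for all }k\le n\big)$$
is at most $C_n\prod_k l_k^{d-2}$. As $r\to0$ it converges to a continuous function $G_n$ on $\Omega_n$. This function is symmetric and homogeneous of degree $n(d-2)$, and
$$G_n(z_1,\dots,z_n)\asymp\prod_{k=1}^n l_k^{d-2}\min\Big\{1,\frac{\operatorname{Im}z_k}{l_k}\Big\}^{\beta+d-2}.\tag{1}$$
Here $\beta+d-2>0$, and the constants depend only on $\kappa$ and $n$.

The product $\prod_k l_k^{d-2}$ is integrable on bounded sets, as one sees by integrating in the order $z_n,\dots,z_1$. Thus the approximations in (F2), tested against functions in $C_c(\mathbb H)$, are bounded in every $L^p$. Dominated convergence shows that $\mathbb E\mu^{\otimes n}$ has density $G_n$. The same order of integration gives
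$$\|\mu(E)\|_{L^n}\le C_n\sup_x\int_E|z-x|^{d-2}dz .$$
So $\mu(B(0,M))$ has all moments. Since $d>1$, we also get
$$\big\|\mu\big(B(0,M)\cap\{\operatorname{Im}z<h\}\big)\big\|_{L^n}\le C_{n,M}\,h.\tag{2}$$

**(F4) Multiple crossings.** There are exponents $\Delta_m\to\infty$ such that, for $z_0\in\mathbb H$ with $|z_0|\le M$ and $0<r<R\le1$,
$$\mathbb P\big(\gamma\text{ crosses }\{r<|z-z_0|<R\}\text{ at least }m\text{ times}\big)\le C_{m,M}(r/R)^{\Delta_m}.$$
Kemppainen and Smirnov derive this bound in the unit disc from their Condition G2 [KS, Proposition 3.5]. They verify that condition for $\mathrm{SLE}_\kappa$, $\kappa<8$, in [KS, §1.4]. A Möbius map transfers the bound to bounded parts of $\mathbb H$.

**(F5) Harmonic measure.** Brownian motion started at $0$ and stopped on the unit circle hits a continuum $E\subset\overline{\mathbb D}$ with probability at least $c\operatorname{diam}E$ [FRW]. We also use the Koebe and Beurling estimates [La] and standard facts on the boundary behaviour of conformal maps [Po].

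## 3. A uniform derivative bound for Green's functions

The following is a quantitative form of a special case of Hörmander's theorem. We need to know how the constant depends on the operator, so a proof is given in the Appendix.

**Lemma 4.** *Let $U\subset\mathbb R^m$, $m\ge2$, be a ball centred at $0$. Let $X,Y$ be smooth real vector fields on $U$, and let $c$ be a smooth real function. Put $Y_1=X$, $Y_2=Y$ and $Y_{j+1}=[X,Y_j]$ for $j\ge2$. Suppose $|\det(Y_1,\dots,Y_m)|\ge c_0>0$ on $U$. Then every smooth real solution of $(X^2+Y+c)\Gamma=0$ satisfies*
$$|\partial^\alpha\Gamma(0)|\le C\sup_U|\Gamma|.$$
*The constant depends only on $m,\alpha,U,c_0$ and on bounds for finitely many derivatives of $X,Y,c$.*

On $\Omega_n\subset\mathbb R^{2n}$, let $X$ be the real vector field with flow $\dot z_j=1$ for all $j$. Let $Y$ be the one with flow $\dot z_j=2a/z_j$. Put
$$\mathcal L=X^2+Y-2a(2-d)\sum_j\operatorname{Re}z_j^{-2}.$$

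**Lemma 5.** *$G_n$ is smooth on $\Omega_n$, and $\mathcal LG_n=0$.*

*Proof.* Let $f\in C_c^\infty(\Omega_n)$. Write $h_t=Z_t^{-1}$ and
$$f_t(w)=f(h_t(w_1),\dots,h_t(w_n))\prod_j|h_t'(w_j)|^d .$$
Let $\sigma=\epsilon^2\wedge\inf\{t:|W_t|=\epsilon\}$, with $\epsilon$ small. For $t\le\sigma$, the function $f$ is supported in $H_t^n$, and $f_t$ is supported in a fixed compact subset of $\Omega_n$. By (F2),
$$\int fG_n=\mathbb E\int f_{t\wedge\sigma}G_n .$$

Put $W_t^*=\max_{s\le t}|W_s|$. On that compact set, the Loewner equation gives
$$h_t(w)=w-W_t-\frac{at}{w}+O(t^2+tW_t^*),\qquad \log h_t'(w)=\frac{at}{w^2}+O(t^2+tW_t^*).$$
By Taylor's formula, uniformly as $t\to0$,
$$\mathbb Ef_{t\wedge\sigma}=f+\frac t2\Big(X^2-Y+2ad\sum_j\operatorname{Re}w_j^{-2}\Big)f+o(t).$$
Since $\operatorname{div}Y=-4a\sum_j\operatorname{Re}w_j^{-2}$, the operator in brackets is $\mathcal L^*$. Thus $\mathcal LG_n=0$ in the sense of distributions.

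Now use the coordinates $u_j=-1/z_j\in\mathbb H$. Let $V_k$ be the real vector field with flow $\dot u_j=u_j^k$. Then
$$\mathcal L=V_2^2-2aV_3-2a(2-d)\sum_j\operatorname{Re}u_j^2,\qquad [V_2,V_k]=(k-2)V_{k+1}.\tag{3}$$
The $2n$ numbers $u_j,\bar u_j$ are distinct and nonzero. By the Vandermonde determinant, $V_2,\dots,V_{2n+1}$ form a basis at every point. Hörmander's theorem [Hö] shows that $G_n$ is smooth. ∎

That basis degenerates when points collide or approach $\mathbb R\cup\{\infty\}$. The next proof removes the degeneration by a change of coordinates.

**Proposition 6.** *Let $n\ge1$ and $\eta\in(0,1)$, and let $\alpha$ be a multi-index. There is $C=C(n,\eta,\alpha)$ such that*
$$|\partial_{z_1}^\alpha G_n(z_1,\dots,z_n)|\le C\,G_n(z_1,\dots,z_n)$$
*at every point of $\Omega_n$ with $\operatorname{Im}z_1\ge\eta$, $|z_1|\le2$ and $|z_2|,\dots,|z_n|\ge3$. The derivatives are taken in the two real coordinates of $z_1$.*

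*Proof.* Fix such a point and put $u_j=-1/z_j$. All constants below are independent of the point. The polynomial
$$\Pi(u)=\prod_{j=1}^n(u-u_j)(u-\bar u_j)$$
is real and monic. Its coefficients are bounded, because $|u_j|\le1/\eta$.

Let $\mathcal P\cong\mathbb R^{2n}$ be the space of real polynomials of degree less than $2n$, with the coefficients as coordinates. By Lagrange interpolation,
$$J(P)=\big(u_j+u_j^2P(u_j)\big)_{j\le n}$$
is an affine bijection from $\mathcal P$ onto $\mathbb C^n$. Let $\Gamma(P)$ be the value of $G_n$ at the configuration with $u$-coordinates $J(P)$.

*Step 1: the operator is uniformly nondegenerate on $\mathcal P$.* The pullback of $V_k$ under $J$ is
$$\tilde V_k(P)=\text{the remainder of }u^{k-2}(1+uP(u))^k\text{ modulo }\Pi .$$
Indeed, multiplying this by $u^2$ and evaluating at $u_j$ gives $(u_j+u_j^2P(u_j))^k$.

As $\Pi$ is monic, $\tilde V_k$ depends polynomially on the coefficients of $P$ and $\Pi$. So each derivative of $\tilde V_k$ is uniformly bounded for $\|P\|\le1$. The same holds for the zeroth-order term in (3). Moreover,
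$$\big(\tilde V_2(0),\dots,\tilde V_{2n+1}(0)\big)=(1,u,\dots,u^{2n-1})$$
is the standard basis of $\mathcal P$. Hence the determinant of these fields is at least $1/2$ on a ball $U$ of fixed radius about $0$.

*Step 2: $\Gamma\le C\,\Gamma(0)$ on $U$, after shrinking $U$ by a fixed factor.* In the $z$-coordinates, $J(P)$ is the configuration $(\Psi(z_j))_{j\le n}$, where
$$\Psi(z)=z+b(-1/z),\qquad b(u)=\frac{P(u)}{1+uP(u)} .$$
For small $\|P\|$ we have $|b|,|b'|\le C\|P\|$ on $\{|u|\le1/\eta\}$. Therefore, if $U$ is small enough and $|z|,|z'|\ge\eta$,
$$|\Psi(z)-z|\le\tfrac12|z|,\qquad |\Psi(z)-\Psi(z')-(z-z')|\le\tfrac12|z-z'| .$$
Since $\Psi(\bar z)=\overline{\Psi(z)}$, the choice $z'=\bar z$ controls imaginary parts as well. Thus the new configuration lies in $\Omega_n$, and each $l_k$ and each $\operatorname{Im}z_k$ changes by a factor of at most $2$. The claim follows from (1).

By Lemmas 4 and 5, formula (3) and these two steps,
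$$|\partial_P^{\alpha'}\Gamma(0)|\le C_{\alpha'}\Gamma(0)\qquad\text{for every multi-index }\alpha'.\tag{4}$$

*Step 3: moving only the first point.* Put $\Pi_1(u)=\prod_{j\ge2}(u-u_j)(u-\bar u_j)$. We have $|u_1|\ge\frac12$, $\operatorname{Im}u_1\ge\eta/4$, and $|u_j|\le\frac13$ for $j\ge2$. So $|u_1^2\Pi_1(u_1)|$ is bounded below.

For $v\in\mathbb C$, let $\ell_v$ be the real polynomial of degree at most one with
$$\ell_v(u_1)=\frac{v}{u_1^2\Pi_1(u_1)} .$$
The map $v\mapsto\ell_v\Pi_1\in\mathcal P$ is real-linear with bounded norm, and
$$J(\ell_v\Pi_1)=(u_1+v,u_2,\dots,u_n).$$
Hence (4) bounds the derivatives of $G_n$ in $u_1$. Since $z_1$ ranges over a fixed compact subset of $\mathbb H$, it also bounds those in $z_1$. ∎

## 4. A stopping time that isolates a cell

Fix $z_0\in\mathbb H$, and let $\tau$ be the first time at which $z_0\notin H_t$. For $t<\tau$ put
$$\rho_t=\operatorname{dist}(z_0,\partial H_t),\qquad \Upsilon_t=\frac{\operatorname{Im}Z_t(z_0)}{|Z_t'(z_0)|},\qquad \Theta_t=\arg Z_t(z_0),\qquad S_t=\sin\Theta_t .$$
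The process $\Upsilon$ is continuous and decreasing. Koebe's theorem gives $\Upsilon_t/2\le\rho_t\le2\Upsilon_t$.

**Lemma 7.** *Let $\sigma$ be a stopping time. Almost surely, if $\sigma<t<\tau$, $\rho_\sigma<R$ and $\gamma[\sigma,t]\subset B(z_0,R)$, then*
$$\frac{\operatorname{Im}Z_t(z_0)}{|Z_t(w)-\overline{Z_t(z_0)}|}\le C\Big(\frac{\rho_t}{\rho_\sigma}\Big)^{1/2}\qquad\text{for all }w\in H_t\setminus B(z_0,R).$$

*Proof.* The circle about $z_0$ through $w$ meets $\partial H_\sigma$, because $H_\sigma$ is simply connected and $\rho_\sigma<R$. Let $\ell$ be a half-open arc of this circle, running from $w$ up to its first point on $\partial H_\sigma$. It avoids $\gamma[\sigma,t]$, so $\ell\subset H_t$. The curve $Z_\sigma(\ell)$ ends at a point $x\in\mathbb R$.

Let $\tilde\gamma$ be the initial piece of the SLE curve restarted at $\sigma$ that $Z_\sigma^{-1}$ maps onto $\gamma[\sigma,t]$. Then $x\notin\tilde\gamma$, since $Z_\sigma^{-1}(x)\notin B(z_0,R)$. Also, $x$ is accessible from the unbounded component of $\mathbb H\setminus\tilde\gamma$, so it does not lie between two points of $\tilde\gamma\cap\mathbb R$. Hence a closed real half-line $I$ with endpoint $x$ avoids $\tilde\gamma$.

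The map $Z_t\circ Z_\sigma^{-1}$ extends across $I$ by reflection. Therefore
$$E=Z_t(\ell)\cup(Z_t\circ Z_\sigma^{-1})(I)\cup\{\infty\}$$
is a continuum containing $Z_t(w)$ and $\infty$. The map $Z_t^{-1}$ sends its finite points into $\ell\cup\partial H_\sigma$, which lies outside $B(z_0,\rho_\sigma)$.

Put $\zeta=Z_t(z_0)$. By conformal invariance and Beurling's estimate, Brownian motion started at $\zeta$ and stopped on $\mathbb R$ hits $E$ with probability at most $C(\rho_t/\rho_\sigma)^{1/2}$. On the other hand, the map $z\mapsto(z-\zeta)/(z-\bar\zeta)$ sends $E$ to a continuum in $\overline{\mathbb D}$ of diameter at least $2\operatorname{Im}\zeta/|Z_t(w)-\bar\zeta|$. Now apply (F5). ∎

**Lemma 8.** *Let $M,N\ge1$ and $\varepsilon\in(0,1)$. There are $\eta,\delta_0,C>0$ with the following property. Suppose $\delta<\delta_0$, $R=\delta^{1-\varepsilon}$, $|z_0|\le M$ and $\operatorname{Im}z_0\ge R$. Then there is a stopping time $T$ such that:*

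(a) *on $\{T<\infty\}$ we have $B(z_0,10\delta)\subset H_T$, $S_T\ge\eta$, and*
$$|Z_T(w)|\ge3|Z_T(z_0)|\quad\text{for all }w\in H_T\setminus B(z_0,R);$$

(b) $\mathbb P\big(T=\infty,\ \gamma\cap B(z_0,\delta)\ne\emptyset\big)\le C\delta^N$.

*Proof.* Choose $m$ with $\varepsilon\Delta_m/2\ge N$. Put
$$\omega=\delta^{\varepsilon/(8m)},\qquad r_j=\delta^{1-\varepsilon/2}\omega^j,\qquad\sigma_j=\inf\{t<\tau:\Upsilon_t=r_j\}\qquad(0\le j\le2m).$$
Note that $r_0<R\le\Upsilon_0$ and $r_{2m}=\delta^{1-\varepsilon/4}$. We will choose $\eta\le\frac12$ independently of $\delta$, and then take $\delta_0$ small. For $0\le i<m$ let
$$T_i=\inf\{t\in[\sigma_{2i+1},\tau):\ S_t\ge\eta,\ \Upsilon_t\ge r_{2i+2}\}.$$
Call $i$ *successful* if $T_i<\infty$ and $\gamma[\sigma_{2i},T_i]\subset B(z_0,R)$. Let $T=T_i$ for the first successful $i$, and $T=\infty$ if there is none. This is a stopping time.

*Proof of (a).* Suppose $T=T_i<\infty$. Then $S_T\ge\eta$ and $\rho_T\ge r_{2m}/2\ge10\delta$. Also $\rho_{\sigma_{2i}}\le 2r_0<R$ and $\rho_T/\rho_{\sigma_{2i}}\le4\omega$. For $w\in H_T\setminus B(z_0,R)$, Lemma 7 gives
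$$|Z_T(w)|\ge(c\eta\omega^{-1/2}-1)|Z_T(z_0)|\ge3|Z_T(z_0)|$$
once $\delta$ is small.

*Proof of (b).* Suppose $\gamma$ enters $B(z_0,\delta)$. When it first reaches the closure of this disc, the disc lies in $H_t$, since the curve never enters the interior of its past hull. At that time $\Upsilon_t\le2\delta<r_{2m}$. So it suffices to bound $\mathbb P(\sigma_{2m}<\infty,\ T=\infty)$.

First we show that each $T_i$ is very likely to be finite. Consider the clock
$$A_t=\int_0^t\frac{(\operatorname{Im}Z_s(z_0))^2}{|Z_s(z_0)|^4}\,ds=\frac1{2a}\log\frac{\Upsilon_0}{\Upsilon_t}.$$
By Itô's formula, $\Theta$ has quadratic variation $A$ and drift $(1-2a)\cot\Theta\,dA$. Put $b=\min\{1,\beta/2\}$. The drift of $S^b$ is
$$\tfrac b2\big((b-\beta)S^{b-2}\cos^2\Theta-S^b\big)\,dA .$$
While $S\le\eta$, this is at most $-c\,\eta^{b-2}dA$, where $c=c(\kappa)>0$.

During such a period $0\le S^b\le\eta^b$. By optional stopping, starting from any stopping time before $\tau$, the conditional expected increase of $A$ until either $S\ge\eta$ or time $\tau$ is at most $\eta^2/c$. So the conditional probability that $A$ increases by $2\eta^2/c$ with $S<\eta$ throughout is at most $\frac12$.

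Between $\sigma_{2i+1}$ and $\sigma_{2i+2}$, the clock increases by $\log(1/\omega)/(2a)$. Iterating the last bound gives
$$\mathbb P(\sigma_{2i+2}<\infty,\ T_i=\infty)\le2\,\omega^{c'/\eta^2},\qquad c'=c'(\kappa)>0.$$
Choose $\eta$ so that $c'\varepsilon/(8m\eta^2)\ge N$. The right side is then at most $2\delta^N$.

It remains to treat the event that $\sigma_{2m}$ and all the $T_i$ are finite, but no $i$ is successful. On this event, $\gamma$ has a point outside $B(z_0,R)$ in each time interval $[\sigma_{2i},\sigma_{2i+2}]$. In the same interval it also visits $B(z_0,r_0)$, because
$$\rho_{\sigma_{2i+1}}\le2r_{2i+1}<r_{2i}/2\le\rho_{\sigma_{2i}}.$$
So $\gamma$ crosses $\{r_0<|z-z_0|<R\}$ at least $m$ times. Since $r_0/R=\delta^{\varepsilon/2}$, (F4) bounds the probability by $C\delta^N$. ∎

## 5. An isolated cell is almost centred

Let $B=B(z_0,\delta)$, and let $f$ be a bounded Borel function that vanishes outside $B$. We measure its cancellation by
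$$[f]_k=\sup\Big\{\delta^{-2}\Big|\int_Bfv\,dz\Big|:\ v\in C^\infty(B),\ |\partial^\alpha v|\le\delta^{-|\alpha|}\text{ for }|\alpha|\le k\Big\}.$$

**Proposition 9.** *In the setting of Lemma 8, let $n,k\ge1$. Let $h_1,\dots,h_n$ be Borel functions with $|h_j|\le1$ that vanish outside $B(0,M)\setminus B(z_0,R)$. Then*
$$\Big|\mathbb E\Big[\mu(f)\prod_{j=1}^n\mu(h_j)\Big]\Big|\le C\big([f]_k+\delta^N\|f\|_\infty\big),$$
*where $C$ depends only on $M,N,\varepsilon,n,k$.*

*Proof.* We may assume $\delta$ is as small as we wish. Take $T$ from Lemma 8, with $2N$ in place of $N$. We have $\mu(f)=0$ unless $\gamma$ meets $B$, and $\mu(B(0,M+1))$ has all moments. By Cauchy–Schwarz, the event $\{T=\infty\}$ contributes at most $C\delta^N\|f\|_\infty$.

Now work on $\{T<\infty\}$. Put $Z=Z_T/|Z_T(z_0)|$, and let $\nu$ be the restriction of $\mu$ to $\mathbb H\setminus H_T$. By (F2) and homogeneity, the conditional moment densities of $\mu|_{H_T}$ are
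$$G^T(z_1,\dots,z_q)=G_q(Z(z_1),\dots,Z(z_q))\prod_{i=1}^q|Z'(z_i)|^{2-d}.$$
Since $B\subset H_T$,
$$\mathbb E\Big[\mu(f)\prod_j\mu(h_j)\,\Big|\,\mathcal F_T\Big]=\sum_{I\subset\{1,\dots,n\}}\prod_{j\notin I}\nu(h_j)\int_{H_T^I}\prod_{j\in I}h_j(w_j)\int_Bf(z)\,G^T(z,w_I)\,dz\,dw_I.\tag{5}$$

Fix $I$ and distinct points $w_j\in H_T\setminus B(z_0,R)$, $j\in I$. Set $v(z)=G^T(z,w_I)$. By Lemma 8(a), $|Z(w_j)|\ge3$.

The map $Z$ sends $B(z_0,10\delta)$ univalently into $\mathbb H$. By the Schwarz lemma, $|Z-Z(z_0)|\le\frac12\operatorname{Im}Z(z_0)$ on $B(z_0,2\delta)$. Hence $\operatorname{Im}Z\ge\eta/2$ and $|Z|\le2$ there. By Koebe's distortion theorem, $\log|Z'/Z'(z_0)|$ is bounded there by an absolute constant. Interior estimates for harmonic functions show that, on $B$, the derivatives of order $i\ge1$ of $Z$ and of $\log|Z'|$ are $O(\delta^{-i})$.

Proposition 6 and the chain rule now give
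$$|\partial^\alpha v|\le C\delta^{-|\alpha|}\,v\quad\text{on }B,\qquad|\alpha|\le k.$$
The case $|\alpha|=1$ implies $\sup_Bv\le C\inf_Bv$. Therefore
$$\Big|\int_Bfv\,dz\Big|\le C[f]_k\,\delta^2\sup_Bv\le C[f]_k\int_Bv\,dz.$$

Insert this bound in (5). Then use (5) again, with $\mathbf 1_B$ and $|h_j|$ in place of $f$ and $h_j$. The left side of (5) has modulus at most
$$C[f]_k\,\mathbb E\Big[\mu(B)\prod_j\mu(|h_j|)\,\Big|\,\mathcal F_T\Big].$$
Its expectation is at most $C[f]_k\,\mathbb E\,\mu(B(0,M+1))^{n+1}$. ∎

## 6. Square-root cancellation and the proof of Theorem 1

Fix $M\ge1$ and constants $K_0,K_1,\dots$. For $\lambda\ge1$, call a pair $(\chi,\psi)$ *$\lambda$-admissible* if:

- $\chi\in C_c^\infty(B(0,M))$ and $|\partial^\alpha\chi|\le K_{|\alpha|}\lambda^{|\alpha|/2}$ for all $\alpha$;
- $\psi$ is real and smooth, and on $\operatorname{supp}\chi$ we have $|\nabla\psi|\ge1/M$ and $|\partial^\alpha\psi|\le K_{|\alpha|}$ for all $\alpha$.

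Fix also a nonnegative $\theta\in C_c^\infty(B(0,1))$ with $\sum_{q\in\mathbb Z^2}\theta(\cdot-q)=1$.

**Proposition 10.** *For every integer $p\ge1$ and every $\varepsilon\in(0,\frac12)$,*
$$\|\mu(\chi e^{i\lambda\psi})\|_{L^{2p}}\le C\lambda^{-d/2+2\varepsilon},$$
*uniformly in $\lambda\ge1$ and in $\lambda$-admissible pairs.*

*Proof.* We may assume $\lambda$ is large. Put $\delta=\lambda^{\varepsilon-1}$ and $R=\delta^{1-\varepsilon}$, so that $R\le\lambda^{2\varepsilon-1}$. It suffices to bound the norm by $CR^{d/2}$. Write
$$\chi e^{i\lambda\psi}=\sum_{q\in\delta\mathbb Z^2}f_q,\qquad f_q=\theta\big((\cdot-q)/\delta\big)\,\chi e^{i\lambda\psi}.$$
By (2), the terms with $\operatorname{Im}q<R$ together contribute at most $CR\le CR^{d/2}$ to the norm. Discard them. There remain $O(\delta^{-2})$ nonzero terms.

Since $\lambda^{1/2}\le\delta^{-1}$, the amplitude of $f_q$ has derivatives of order $i$ of size $O(\delta^{-i})$. Integrate by parts $k$ times using the operator $(i\lambda|\nabla\psi|^2)^{-1}\nabla\psi\cdot\nabla$, which fixes $e^{i\lambda\psi}$. This gives
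$$[f_q]_k=[\bar f_q]_k\le C_k(\lambda\delta)^{-k}=C_k\lambda^{-\varepsilon k}.$$

Expand $\mathbb E|\sum_q\mu(f_q)|^{2p}$ as a sum over $O(\delta^{-4p})$ tuples $(q_1,\dots,q_{2p})$.

*Tuples with an isolated cell.* Suppose some $q_i$ is at distance more than $2R$ from every $q_j$ with $j\neq i$. Apply Proposition 9 with $z_0=q_i$ and with $M+1$ in place of $M$. The corresponding term is $O(\lambda^{-\varepsilon k}+\delta^N)$. If $k$ and $N$ are large enough in terms of $p$ and $\varepsilon$, all these terms together are $O(R^{dp})$.

*The other tuples.* Since $\sum_q|f_q|\le K_0$, these terms total at most
$$K_0^{2p}\int_{\mathcal N}G_{2p}.$$
Here $\mathcal N$ is the set of configurations in $\mathbb H\cap B(0,M)$ in which every point is within $4R$ of another.

Join two points of such a configuration when they are within $4R$. This produces at most $p$ clusters, each of diameter at most $8pR$. Fix the partition of the indices into clusters. By symmetry of $G_{2p}$, we may order the variables so that one representative of each cluster comes first.

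Use $G_{2p}\le C\prod_kl_k^{d-2}$, and integrate from the last variable to the first. Each non-representative ranges over a disc of radius $8pR$ and contributes $O(R^d)$. Each representative contributes $O(1)$. There are at least $p$ non-representatives, so the integral is $O(R^{dp})$. Summing over the finitely many partitions completes the proof. ∎

**Proof of Theorem 1.** Fix integers $M,L\ge2$. For $\lambda=2^j$ put $h=\lambda^{-1/L}$. Let $\mathcal T_j$ be the family of functions
$$z=x+iy\ \longmapsto\ \theta\big((z-q)/h\big)\,x^{\alpha_1}y^{\alpha_2}\,e^{i\lambda P(x,y)}$$
subject to the following conditions:

- $q\in h\mathbb Z^2$, $|q|\le M$, and $\alpha_1+\alpha_2\le3L$;
- $P$ is a polynomial of degree at most $3L$ with coefficients in $\lambda^{-3}\mathbb Z\cap[-M,M]$;
- $|\nabla P|\ge1/M$ on $B(q,h)$.

These functions come from $\lambda$-admissible pairs, with constants depending only on $M$ and $L$. The cardinality of $\mathcal T_j$ grows at most polynomially in $\lambda$.

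By Proposition 10 with $\varepsilon=1/(4L)$ and Markov's inequality, each $f\in\mathcal T_j$ satisfies
$$\mathbb P\big(|\mu(f)|>\lambda^{-d/2+1/L}\big)\le C_p\lambda^{-p/L}.$$
Take $p$ large and apply the Borel–Cantelli lemma. Almost surely, for all $M,L$ and all $j\ge j_0(M,L)$,
$$\max_{f\in\mathcal T_j}|\mu(f)|\le\lambda^{-d/2+1/L}.\tag{6}$$

Fix an outcome for which this holds, and let $V,\Phi,\varphi$ and $L$ be given. For large $|\xi|$, choose $\lambda=2^j$ with $\lambda\le|\xi|<2\lambda$, and put $\psi=-2\pi\,\xi\cdot\Phi/\lambda$. On a compact neighbourhood of $\operatorname{supp}\varphi$, each derivative of $\psi$ is bounded and $|\nabla\psi|$ is bounded below, uniformly in $\xi$.

Decompose $\varphi e^{i\lambda\psi}$ using the $O(h^{-2})$ cutoffs $\theta((\cdot-q)/h)$ that meet $\operatorname{supp}\varphi$. In each piece, replace $\varphi$ and $\psi$ by their Taylor polynomials of degree $3L$ at $q$. Expand these in monomials, and round the coefficients of the phase to $\lambda^{-3}\mathbb Z$. Since $h^{3L}=\lambda^{-3}$, the total change in the integrand is $O(\lambda^{-2})$, and it is supported in a fixed bounded set.

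For a suitable $M$ independent of $\xi$, each new piece is a linear combination of boundedly many members of $\mathcal T_j$, with bounded coefficients. By (6),
$$|\mu(\varphi e^{i\lambda\psi})|\le Ch^{-2}\lambda^{-d/2+1/L}+C\lambda^{-2}\le C\lambda^{-d/2+3/L}.$$
As $L$ is arbitrary, the theorem follows. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** (i) The support of $\mu$ is $\gamma$, so we can choose a nonnegative $\varphi\in C_c^\infty(V)$ with $\mu(\varphi)=1$. The probability measure $\Phi_*(\varphi\mu)$ has compact support in $\Phi(\gamma\cap V)$. By Theorem 1, and because $\Phi$ is locally Lipschitz,
$$d\le\dim_F\Phi(\gamma\cap V)\le\dim_H\Phi(\gamma\cap V)\le d .$$

(ii) Let $\iota(z)=-1/z$. By the Kellogg–Warschawski theorem [Po], both $F$ and $F\circ\iota$ extend to smooth local diffeomorphisms of a neighbourhood of $\mathbb H\cup\mathbb R$. By (F1) and (F2), the measure $\mu'=\iota_*(|\iota'|^d\mu)$ has the same law as $\mu$.

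Take $\varphi\in C_c^\infty(\mathbb C)$ equal to $1$ near $0$. Then $1-\varphi\circ\iota$ also belongs to $C_c^\infty(\mathbb C)$, and
$$\mu_D=F_*\big(\varphi|F'|^d\mu\big)+(F\circ\iota)_*\big((1-\varphi\circ\iota)\,|(F\circ\iota)'|^d\mu'\big).$$
Theorem 1 applies to both terms, so $\dim_F\mu_D\ge d$. The reverse inequality holds because the support of $\mu_D$ has Hausdorff dimension $d$. ∎

For Theorem 3 we use conformal restriction. A *Brownian excursion* in $\mathbb H$ is a process started at $0$ whose real part is a Brownian motion and whose imaginary part is an independent three-dimensional Bessel process. The *filling* of a closed set $A\subset\overline{\mathbb H}$ is the union of $A$ with those components of $\overline{\mathbb H}\setminus A$ that do not meet $\mathbb R$.

Lawler, Schramm and Werner [LSW2] proved that the filling of the union of five independent excursions has the same law as the filling of the union of eight independent $\mathrm{SLE}_{8/3}$ curves. Let $K$ have this law.

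We also use a standard topological fact: every neighbourhood of a point of a nondegenerate continuum contains a nondegenerate subcontinuum.

**Proof of Theorem 3.** *Step 1: almost surely, every nondegenerate continuum $E\subset\partial K\cap\mathbb H$ has $\dim_FE\ge4/3$.*

Realize $K$ by eight $\mathrm{SLE}_{8/3}$ curves. They cover $E$. By Baire's theorem one of them, say $\gamma$, contains a nonempty relatively open subset of $E$. Hence it contains a nondegenerate subcontinuum of $E$. Since $\gamma$ is simple and tends to infinity, this subcontinuum is an arc of $\gamma$. It therefore contains $\gamma\cap V$ for some open $V$ meeting $\gamma$. Theorem 2(i) with $\kappa=8/3$ proves the claim.

*Step 2: transfer to one excursion.* Now realize $K$ by five excursions $e_1,\dots,e_5$. Condition on the path $b=e_1|_{[1,2]}$. Let $z_*$ be a rightmost point of $b$, and suppose $\operatorname{Re}z_*>0$. Almost surely neither endpoint of $b$ is rightmost. So we can choose $0<r<\operatorname{Im}z_*$ with
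$$\operatorname{Re}z_*-r>\max\{0,\operatorname{Re}b(1),\operatorname{Re}b(2)\}.$$
Put
$$\Sigma=\{z:\ \operatorname{Re}z\ge\operatorname{Re}z_*-r,\ \ 0\le\operatorname{Im}z\le\operatorname{Im}z_*+r\}.$$

With positive conditional probability, $e_1[0,1]$, $e_1[2,\infty)$ and $e_2,\dots,e_5$ all avoid $\Sigma$. Indeed, the imaginary parts are transient, so they exceed $\operatorname{Im}z_*+r$ after some finite time. The real parts are independent of the imaginary parts. Each is a Brownian motion, or a Brownian bridge, whose prescribed endpoints lie to the left of $\Sigma$. With positive probability they all stay to the left of $\Sigma$ until that time.

On this event, let $O$ be the component of $\mathbb H\setminus\bigcup_ie_i$ that contains $\Sigma\cap\mathbb H\cap\{\operatorname{Re}z>\operatorname{Re}z_*\}$. It is unbounded, simply connected and disjoint from $K$, and $z_*\in\partial O$. Its boundary in the Riemann sphere is a continuum. So $\partial O$ contains a nondegenerate continuum $E\subset B(z_*,r)$.

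We have $E\subset\partial K\cap\mathbb H$. Also $E\subset b[1,2]$, since no other part of the excursions meets $\Sigma$. As $O$ lies in the unbounded component of $\mathbb C\setminus b[1,2]$, the set $E$ is contained in the frontier of $b$.

By Step 1, with positive conditional probability the frontier of $b$ has Fourier dimension at least $4/3$. This property depends only on $b$. Hence it holds for almost every $b$ with $\operatorname{Re}z_*>0$.

*Step 3: transfer to Brownian motion.* The point $b(1)$ has a positive density on $\mathbb H$. Given $b(1)=z$, the law of $b(1+\cdot)-z$ is equivalent to planar Wiener measure restricted to the paths whose imaginary part stays above $-\operatorname{Im}z$. Take $\operatorname{Re}z>0$, and let $\operatorname{Im}z\to\infty$ along non-exceptional values of $z$. It follows that the Brownian frontier almost surely has Fourier dimension at least $4/3$. Its Hausdorff dimension is $4/3$ by [LSW1]. ∎

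## Appendix. Proof of Lemma 4

We follow Kohn's argument [Ko]. Let $U'=\frac12U$. Multiply the coefficients by a fixed cutoff in $C_c^\infty(U)$ equal to $1$ near $\overline{U'}$. Write $\mathcal L=X^2+Y+c$, $\Lambda=(1-\Delta)^{1/2}$, $\|v\|_s=\|\Lambda^sv\|_{L^2}$ and $\|v\|=\|v\|_0$.

We use three standard facts.

- A pseudodifferential operator of order $s$ maps $H^{t+s}$ to $H^t$.
- A commutator of operators of orders $s$ and $t$ has order $s+t-1$.
- The adjoint of a real vector field $V$ is $-V$ plus a smooth function.

The bounds in these facts involve only finitely many symbol seminorms. Hence all implied constants below have the dependence stated in the lemma.

*The subelliptic estimate.* For real $v\in C_c^\infty(U')$, integration by parts gives
$$\|Xv\|^2\lesssim|(\mathcal Lv,v)|+\|v\|^2.\tag{7}$$
Put $N(v)=\|\mathcal Lv\|+\|v\|$ and $\epsilon_j=2^{1-j}$. We claim that $\|Y_jv\|_{\epsilon_j-1}\lesssim N(v)$. For $j=1$ this follows from (7).

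For $j=2$, the operator $Q=\Lambda^{-1}Y$ has order $0$, so $\|X^*Qv\|\lesssim\|Xv\|+\|v\|$. Hence
$$\|Yv\|_{-1/2}^2=(\mathcal Lv-cv,Qv)-(Xv,X^*Qv)\lesssim N(v)^2.$$

For the step from $j\ge2$ to $j+1$, let $Q=\Lambda^{\epsilon_j-2}Y_{j+1}$, which has order $\epsilon_j-1$. Then
$$\|Y_{j+1}v\|_{\epsilon_{j+1}-1}^2=(Y_jv,X^*Qv)-(Xv,Y_j^*Qv).$$
Commuting $Q$ past the vector fields gives
$$\|X^*Qv\|_{1-\epsilon_j}\lesssim\|Xv\|+\|v\|,\qquad\|Y_j^*Qv\|\lesssim\|Y_jv\|_{\epsilon_j-1}+\|v\|.$$
This proves the claim.

By the determinant bound, each coordinate derivative is a combination of $Y_1,\dots,Y_m$ with controlled smooth coefficients. With $\epsilon=\epsilon_m$ we obtain
$$\|v\|_\epsilon\lesssim\|\mathcal Lv\|+\|v\|.\tag{8}$$

*Iteration.* Take $\chi_0,\chi_1,\chi_2\in C_c^\infty(U')$ with $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. Fix $s\ge0$ and put $E=\|\chi_2\Gamma\|_s$.

Let $A$ be a real operator of order $s$ whose kernel is supported in $(\operatorname{supp}\chi_1)^2$. Then $\|A\Gamma\|\lesssim E$. Since $\mathcal L\Gamma=0$ on $U'$,
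$$\mathcal LA\Gamma=XA_1\Gamma+A_2\Gamma,\qquad A_1=2[X,A],\qquad A_2=[Y+c,A]-[X,[X,A]].$$
The operators $A_1$ and $A_2$ are of the same kind as $A$.

By (7) and an integration by parts, $\|XA\Gamma\|^2\lesssim E(\|XA\Gamma\|+E)$. Thus $\|XA\Gamma\|\lesssim E$. The same bound for $A_1$ gives $\|\mathcal LA\Gamma\|\lesssim E$. By (8), $\|A\Gamma\|_\epsilon\lesssim E$.

Take $A=\chi_1\Lambda^s\chi_0$. The difference $\Lambda^s\chi_0-A=[\Lambda^s,\chi_1]\chi_0$ has order $s-1$, so
$$\|\chi_0\Gamma\|_{s+\epsilon}\lesssim\|\chi_2\Gamma\|_s .$$
Iterate finitely many times from $s=0$, with nested cutoffs equal to $1$ near the origin. Sobolev embedding completes the proof. ∎
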